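\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}

\title[Invariants of free convolution]{Conformal mapping, invariants and symmetries of free convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Classical convolution has no nonzero continuous additive invariant defined on all probability measures. We show that free convolution has enough of them to separate points, and we determine them all. Every Borel additive invariant is weakly continuous, and the invariants are the series of free cumulants $\sum c_n\kappa_n$ such that $\sum c_nz^n$ is entire and bounded in a sector around the real axis. The proof rests on a nonlinear L\'evy-Khinchine representation, valid for every probability measure, which also shows that every measure is a free factor of a freely infinitely divisible one. We deduce a description of all automorphisms of free convolution, and that every homomorphism from free to classical convolution is degenerate.
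\end{abstract}

\maketitle

\section{Introduction}

Let $\cM$ be the set of probability measures on the real line, with the weak topology. Classical convolution is linearised by the logarithm of the Fourier transform. For an infinitely divisible measure this logarithm is given by the L\'evy-Khinchine formula
\begin{equation}\label{LK}
m\,\ell'(0)+\int_\R\Big(\ell(x)-\frac{x\,\ell'(0)}{1+x^2}\Big)\frac{1+x^2}{x^2}\,\sigma(dx),
\end{equation}
where $\ell(x)=e^{ivx}-1$, the number $m$ is real and $\sigma$ is a finite positive measure. For a general measure the logarithm exists only on an interval which depends on the measure, and this defect cannot be repaired. By a theorem of Hal\'asz there is no nonzero continuous homomorphism from $(\cM,*)$ to $\R$, see \cite{M1}, and Mattner \cite{M2} proved that there is no nontrivial one into any Hausdorff group.

Free convolution $\boxplus$ is linearised by the Voiculescu transform $\varphi_\mu$ \cite{V}, \cite{BV1}. If $\mu$ has compact support then $\varphi_\mu(z)=\sum_{n\geq1}\kappa_n(\mu)z^{1-n}$, where the $\kappa_n$ are the free cumulants. At first sight the situation is the same as before. The function $\varphi_\mu$ is defined on a domain which depends on $\mu$, and the free L\'evy-Khinchine formula of Bercovici and Voiculescu, which says that $\varphi_\mu$ is a Nevanlinna function on the upper half-plane, holds only for freely infinitely divisible measures.

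In \cite{B2} Biane found a second, nonlinear, formula. It describes the processes with free increments, started at $0$, whose transition probabilities are homogeneous in time. Apart from the case of a constant generator, their increments satisfy
\begin{equation}\label{biane}
\varphi_{\mu_{s,t}}(z)=\int_s^t\psi(\Phi(z)-r)\,dr,
\end{equation}
where $\psi$ is a Nevanlinna function and $\Phi$ is a conformal mapping. This formula suggests some questions about the whole semigroup $(\cM,\boxplus)$. How much of it can be reached by composing Nevanlinna functions with conformal mappings? Can a L\'evy-Khinchine exponent be attached to every measure? The translation $\psi\mapsto\psi(\cdot-r)$ in (\ref{biane}) comes from a symmetry of free convolution; are there others? This paper answers these questions.

We first show that every probability measure satisfies $\varphi_\mu=\psi\circ\Phi$, where $\psi$ is a Nevanlinna function and $\Phi$ maps a subdomain of the upper half-plane conformally onto the half-plane. This identifies the group generated by $(\cM,\boxplus)$. It also shows that every measure is a free factor of a freely infinitely divisible one (Theorem \ref{group}), a statement whose classical analogue fails for any measure whose Fourier transform has a zero.

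Call \emph{additive invariant} a map $\Lambda:\cM\to\R$ such that $\Lambda(\mu\boxplus\nu)=\Lambda(\mu)+\Lambda(\nu)$. Our main result, Theorem \ref{main}, is that \emph{every Borel additive invariant is weakly continuous, and these invariants correspond bijectively to the real entire functions $\ell(z)=\sum_{n\geq1}c_nz^n$ which are bounded in some sector $|\Im z|\leq\varepsilon|\Re z|$.} The invariant $\Lambda_\ell$ equals $\sum c_n\kappa_n$ on measures with compact support, and it is given by (\ref{LK}) on freely infinitely divisible measures. For instance $\ell(z)=ze^{-z^2}$ gives a weakly continuous additive ``expectation'', defined without any moment assumption, whose value at $\delta_a$ is $a$. The invariants determine the measure through an explicit inversion formula. Thus free convolution, unlike classical convolution, has a global linearisation.

We then obtain two results which require no regularity assumption. Every homomorphism from $(\cM,\boxplus)$ to the classical or to the Boolean convolution semigroup takes its values in the point masses (Corollary \ref{nohom}), so that the Bercovici-Pata bijection \cite{BP} has no extension of this kind. Every automorphism of $(\cM,\boxplus)$ acts on Voiculescu transforms by
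$$\varphi_\mu(z)\longmapsto a\,\varphi_\mu\Big(\frac{z-b}{a}\Big)+\Lambda(\mu)$$
for some additive invariant $\Lambda$ (Theorem \ref{aut}).

The arithmetic of $(\cM,\boxplus)$ was studied by Chistyakov and G\"otze \cite{CG} and by Williams \cite{W}. The additive functionals which they use are defined on subsemigroups where the transforms have a common domain. For measures with compact support, the existence of an infinitely divisible multiple follows from the superconvergence results of \cite{BV2}. L\'evy-Khinchine formulas with a signed measure are considered in \cite{HMSU}; they require $\varphi_\mu$ to extend to the whole half-plane. The plan of describing a group of differences and then its linear forms is modelled on Mattner's characterisation of the classical cumulants \cite{M1}, which builds on the convolution quotients of Ruzsa and Sz\'ekely.

Section 2 collects the facts that we need from complex analysis and free probability. In section 3 we construct the conformal mappings and the group of free convolution. Section 4 contains the classification of the invariants, and section 5 that of the automorphisms.

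\section{Preliminaries}

Unless another source is given, the results recalled here are in \cite{BV1}.

\subsection{Analytic functions on the half-plane}

\subsubsection{Nevanlinna functions}\label{nev}
Let $\C^\pm$ be the upper and lower half-planes. For $0<\theta<\pi/2$ and $\beta>0$ consider the truncated cone
$$\Gamma_{\theta,\beta}=\{z\,|\,\theta\leq\arg z\leq\pi-\theta,\ |z|\geq\beta\}.$$
As in \cite{B2}, a Nevanlinna function is an analytic map $\psi:\C^+\to\C^-\cup\R$. Let $\cN$ be the set of those for which $\Im\psi(iy)=o(y)$ as $y\to+\infty$. They are the functions
\begin{equation}\label{rep}
\psi(z)=m+\int_\R\frac{1+xz}{z-x}\,\sigma(dx)
\end{equation}
with $m$ real and $\sigma$ finite and positive, and they are $o(z)$ at infinity in every cone. Within $\cN$, locally uniform convergence is equivalent to convergence of $m$ together with weak convergence of $\sigma$.

Let $\cH$ be the set of harmonic functions
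$$P_\sigma(z)=-\Im\psi(z)=\Im z\int_\R\frac{1+x^2}{|z-x|^2}\,\sigma(dx).$$
It contains the positive constants. Since $P_\sigma(i)=\sigma(\R)$, it also contains every sum $\sum u_k$ with $u_k\in\cH$ and $\sum u_k(i)<\infty$. For $u\in\cH$ put
$$\Omega_u=\{z\in\C^+\,|\,u(z)<\Im z\}.$$
The ratio $u(x+iy)/y$ decreases to $0$ as $y$ increases, therefore the open set $\Omega_u$ is connected. It contains a truncated cone of every aperture, and $\Omega_{u+v}\subset\Omega_u$ for $v\in\cH$.

\subsubsection{Transforms of a measure}\label{transforms}
For $\mu\in\cM$ let $G_\mu(\zeta)=\int(\zeta-x)^{-1}\mu(dx)$ and $F_\mu=1/G_\mu$. The maps $F_\mu$ are exactly the functions $F$ such that $z-F(z)$ belongs to $\cN$. Equivalently they are the analytic maps of $\C^+$ into itself with $F(z)/z\to1$ in every cone, so that they are stable under composition. Weak convergence $\mu_n\to\mu$ is equivalent to locally uniform convergence $F_{\mu_n}\to F_\mu$.

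For every $\theta$ there is $\beta$ such that $F_\mu$ has a right inverse on $\Gamma_{\theta,\beta}$, asymptotic to $z$. The Voiculescu transform is
$$\varphi_\mu(z)=F_\mu^{-1}(z)-z,$$
and we extend it to the reflected cone by $\varphi_\mu(\bar z)=\overline{\varphi_\mu(z)}$. One has
\begin{equation}\label{cone}
\zeta G_\mu(\zeta)-1=\int_\R\frac{x}{\zeta-x}\,\mu(dx),\qquad |\zeta-x|\geq\sin(\theta/2)(|\zeta|+|x|)\quad\text{for }\zeta\in\Gamma_{\theta,\beta},
\end{equation}
hence $F_\mu(\zeta)/\zeta\to1$ in every cone uniformly over a tight family. By Rouch\'e's theorem the same $\beta$ serves for the whole family, and $\varphi_\mu(z)=o(z)$ uniformly. If $\mu_n\to\mu$ then $\varphi_{\mu_n}\to\varphi_\mu$ locally uniformly on these common cones.

\subsection{Free convolution}

\subsubsection{Linearisation}
We identify two analytic functions which agree at the points $iy$ for large $y$. Then $\varphi_\mu$ determines $\mu$ and $\varphi_{\mu\boxplus\nu}=\varphi_\mu+\varphi_\nu$. Free convolution is jointly weakly continuous, and convolution with $\delta_a$ is translation by $a$. The support of $\mu$ is compact if and only if $\varphi_\mu$ is a series $\sum_{n\geq1}\kappa_nz^{1-n}$, with real coefficients, converging near infinity.

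\subsubsection{Infinite divisibility}\label{fid}
The map $\rho\mapsto\varphi_\rho$ is a homeomorphism from the set of freely infinitely divisible measures onto $\cN$. If $u=-\Im\varphi_\rho$ then $F_\rho$ maps $\C^+$ conformally onto $\Omega_u$, with inverse $z+\varphi_\rho(z)$. Indeed the two inversion identities hold in a cone, and they extend analytically to $\C^+$ and to $\Omega_u$.

\subsubsection{Subordination}\label{subord}
For $\mu,\nu\in\cM$ there are maps $\omega_1,\omega_2$, with $z-\omega_j(z)$ in $\cN$, such that $F_{\mu\boxplus\nu}=F_\mu\circ\omega_1=F_\nu\circ\omega_2$, see \cite{B1}. The additivity of $\varphi$ gives
$$(z-\omega_1(z))+(z-\omega_2(z))=z-F_{\mu\boxplus\nu}(z).$$

\section{Conformal mappings associated with a probability measure}

\subsection{The domain of the Voiculescu transform}
We begin by continuing $\varphi_\mu$ from the cones to a domain of the form $\Omega_u$.

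\begin{lemma}\label{domain}
For every $\mu\in\cM$ there exists $u=P_{\tilde\sigma}\in\cH$ such that $\varphi_\mu$ extends analytically to $\Omega_u$ and satisfies $-u\leq\Im\varphi_\mu\leq0$ there. For a weakly convergent sequence $(\mu_n)$ the measures $\tilde\sigma_n$ can be chosen to be tight and of bounded mass.
\end{lemma}

\begin{proof}
Write $F=F_\mu$ and $K(\zeta)=\zeta-F(\zeta)$. Let $\sigma$ be the measure of $K$ in (\ref{rep}) and put
$$v=P_\sigma,\qquad\tau(dx)=(1+x^2)\sigma(dx),\qquad D=\{\zeta\in\C^+\,|\,v(\zeta)\leq\tfrac12\Im\zeta\}.$$
By the Cauchy-Schwarz inequality, for $\zeta,\zeta'\in D$,
$$|K(\zeta)-K(\zeta')|=|\zeta-\zeta'|\,\Big|\int\frac{\tau(dx)}{(\zeta-x)(\zeta'-x)}\Big|\leq\tfrac12|\zeta-\zeta'|,$$
so that
\begin{equation}\label{bilip}
|F(\zeta)-F(\zeta')|\geq\tfrac12|\zeta-\zeta'|.
\end{equation}
Extend $\Re K$ from $D$ to a $\frac12$-Lipschitz function $k:\C\to\R$, and let $h(x)=x-k(x)$ for $x$ real. Then
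\begin{equation}\label{h}
\tfrac12|x|-|k(0)|\leq|h(x)|\leq\tfrac32|x|+|k(0)|.
\end{equation}
Define
$$u(z)=16\,\Im z\int\frac{\tau(dx)}{|z-h(x)|^2}.$$
This is $P_{\tilde\sigma}$, where $\tilde\sigma$ is the image under $h$ of $16\frac{1+x^2}{1+h(x)^2}\sigma(dx)$, a finite measure by (\ref{h}). For $\zeta\in D$ and $x\in\R$ one has
$$|F(\zeta)-h(x)|=|\zeta-x-(k(\zeta)-k(x))+iv(\zeta)|\leq2|\zeta-x|,$$
and therefore
\begin{equation}\label{compare}
\frac{u(F(\zeta))}{\Im F(\zeta)}\geq4\,\frac{v(\zeta)}{\Im\zeta}.
\end{equation}

We claim that $\Omega_u\subset F(D)$. The set $\Omega_u\cap F(D)$ contains $F(iy)$ for large $y$. It is open: if $\zeta\in D$ and $F(\zeta)\in\Omega_u$ then $v(\zeta)<\frac14\Im\zeta$ by (\ref{compare}), so that $\zeta$ is interior to $D$. It is also closed in $\Omega_u$. Indeed, if $\zeta_n\in D$ and $F(\zeta_n)$ converges in $\C^+$, then $(\zeta_n)$ converges by (\ref{bilip}), and its limit is in $D$ because $\Im\zeta_n\geq\frac23\Im F(\zeta_n)$. The claim follows since $\Omega_u$ is connected.

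Thus $F$ has an analytic right inverse $\zeta:\Omega_u\to D$. It extends $F_\mu^{-1}$, as $F_\mu^{-1}(iy)\in D$ for large $y$. For $z\in\Omega_u$ we get $-\Im\varphi_\mu(z)=v(\zeta(z))\geq0$, and this is at most $u(z)$ by (\ref{compare}) and the inequality $\Im\zeta(z)\leq\Im z$.

Suppose now that $\mu_n\to\mu$. Then $K_n\to K$ and $\sigma_n\to\sigma$ weakly. A point $\zeta_0$ with $v(\zeta_0)<\frac12\Im\zeta_0$ belongs to $D_n$ for large $n$, hence $|k_n(0)|\leq|K_n(\zeta_0)|+\frac12|\zeta_0|$ remains bounded. The last assertion follows from (\ref{h}).
\end{proof}

\subsection{The group of free convolution}

\begin{definition}
For each nonzero $u\in\cH$ fix a purely imaginary point $z_u\in\Omega_u$. Let $\cB_u$ be the real vector space of analytic functions $\varphi$ on $\Omega_u$ for which
$$\|\varphi\|_u=|\varphi(z_u)|+\sup_{\Omega_u}\frac{|\Im\varphi|}{u}<\infty,$$
and let $\cG$ be the union of the spaces $\cB_u$.
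\end{definition}

By the Borel-Carath\'eodory inequality the norm controls $\varphi$ on compact subsets of $\Omega_u$, so that $\cB_u$ is a Banach space. Restriction embeds $\cB_u$ in $\cB_{u+v}$, hence $\cG$ is a vector space. By Lemma \ref{domain} it contains all Voiculescu transforms. The next lemma is a converse. It uses the composition of reciprocal Cauchy transforms, that is monotone convolution, whose relation to free convolution is developed in \cite{L}, \cite{N}.

\begin{lemma}\label{absorb}
Let $\rho$ be freely infinitely divisible, with $u=-\Im\varphi_\rho\neq0$. If $\varphi\in\cB_u$ and $|\Im\varphi|\leq u$, then $2\varphi_\rho+\varphi$ is the Voiculescu transform of a probability measure $\nu_\varphi$, which depends continuously on $\varphi$.
\end{lemma}

\begin{proof}
The function $\psi=(\varphi_\rho+\varphi)\circ F_\rho$ is analytic on $\C^+$ and $0\leq-\Im\psi\leq2u\circ F_\rho$. Since $u(F_\rho(iy))=o(y)$, it belongs to $\cN$, so that $\psi=\varphi_\lambda$ for a freely infinitely divisible measure $\lambda$. Let $\nu_\varphi$ be the measure with reciprocal Cauchy transform $F_\rho\circ F_\lambda$. In a cone the inverse of this map is
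$$F_\rho^{-1}(z)+\psi(F_\rho^{-1}(z))=z+2\varphi_\rho(z)+\varphi(z).$$
Each of the maps $\varphi\mapsto\psi\mapsto\lambda\mapsto\nu_\varphi$ is continuous, by sections \ref{transforms} and \ref{fid}.
\end{proof}

\begin{theorem}\label{group}\
\begin{enumerate}
\item For every $\mu\in\cM$ there are a freely infinitely divisible measure $\rho$, a real number $m$ and a finite positive measure $\sigma$ such that
$$\varphi_\mu(z)=m+\int_\R\frac{1+x\Phi(z)}{\Phi(z)-x}\,\sigma(dx),$$
where $\Phi(z)=z+\varphi_\rho(z)$ is the conformal mapping of $F_\rho(\C^+)$ onto $\C^+$.
\item For every $\mu\in\cM$ there is $\nu\in\cM$ such that $\mu\boxplus\nu$ is freely infinitely divisible.
\item One has $\cG=\{\varphi_\mu-\varphi_\nu\,|\,\mu,\nu\in\cM\}$. In other words $\cG$ is the group generated by the semigroup $(\cM,\boxplus)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $u$ as in Lemma \ref{domain}, adding $1$ to it if it vanishes, and choose $\rho$ with $-\Im\varphi_\rho=u$. As in the last proof $\varphi_\mu\circ F_\rho\in\cN$, which gives (1). Lemma \ref{absorb} applied to $-\varphi_\mu$ gives $\nu$ with $\mu\boxplus\nu=\rho\boxplus\rho$, whence (2). Finally, if $\varphi\in\cB_u$, we may replace $u$ by a large multiple and assume $|\Im\varphi|\leq u$. Then $\varphi=\varphi_{\nu_\varphi}-\varphi_{\rho\boxplus\rho}$ for a corresponding $\rho$.
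\end{proof}

The representation in (1) is not unique, and we do not assert that every triple $(\rho,m,\sigma)$ comes from a probability measure.

\subsection{Weak convergence}
The norms $\|\cdot\|_u$ are strong, but the freedom in the choice of $u$ allows them to detect weak convergence.

\begin{lemma}\label{conv}
If $\mu_n\to\mu$ weakly, then there are $u\in\cH$ and a subsequence such that $\varphi_{\mu_{n_k}}-\varphi_\mu\to0$ in $\cB_u$.
\end{lemma}

\begin{proof}
Let $d_n=\varphi_{\mu_n}-\varphi_\mu$. Add the functions given by Lemma \ref{domain} for $\mu_n$ and for $\mu$. We obtain $w_n=P_{\sigma_n}$, with $(\sigma_n)$ tight and of bounded mass, such that $d_n$ is analytic on $\Omega_{w_n}$ and $|\Im d_n|\leq w_n$. Passing to a subsequence we may assume that $\sigma_n$ converges weakly, so that $w_n\to w\in\cH$ locally uniformly. Every compact subset of $\Omega_w$ lies in $\Omega_{w_n}$ for large $n$, and the $\Im d_n$ are uniformly bounded on it. By tightness some truncated cone lies in all the $\Omega_{w_n}$, and by section \ref{transforms} we may choose it so that $d_n\to0$ there. Vitali's theorem shows that $d_n\to0$ locally uniformly on $\Omega_w$.

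For $k\geq1$ choose $R_k$ such that $\sigma_n(\{|x|>R_k\})\leq4^{-k}$ for all $n$. Write $w_n=a_{n,k}+b_{n,k}$, where the two terms come from $|x|\leq R_k$ and from $|x|>R_k$. There is $R'_k$ such that $a_{n,k}(z)\leq4^{-k}$ for $|z|>R'_k$ and all $n$. The set
$$Q_k=\{z\in\C^+\,|\,|z|\leq R_k',\ \Im z\geq1+w(z)\}$$
is compact in $\Omega_w$. Choose an increasing sequence $(n_k)$ such that $Q_k\subset\Omega_{w_{n_k}}$ and $|d_{n_k}|\leq4^{-k}$ on $Q_k$. Put
$$e_k=4^{-k}+b_{n_k,k},\qquad u=1+w+\sum_{k\geq1}2^ke_k.$$
Since $e_k(i)\leq2\cdot4^{-k}$, one has $u\in\cH$. A point $z\in\Omega_u$ either belongs to $Q_k$, or satisfies $|z|>R'_k$ and then $w_{n_k}(z)\leq e_k(z)<\Im z$. In both cases $z\in\Omega_{w_{n_k}}$ and
$$|\Im d_{n_k}(z)|\leq e_k(z)\leq2^{-k}u(z).$$
As $d_{n_k}(z_u)\to0$, the lemma is proved.
\end{proof}

\section{The additive invariants of free convolution}

Let $\cE$ be the space of entire functions $\ell(z)=\sum_{n\geq1}c_nz^n$, with real coefficients, which are bounded on a double sector
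$$S_\theta=\{re^{it}\,|\,r\in\R,\ |t|\leq\theta\}$$
for some $\theta>0$. We always take $\theta<\pi/4$.

\subsection{An estimate in cones}\label{estimate}
Fix $\theta$ and let $\mu$ range over a tight family. By section \ref{transforms} and Cauchy's estimate in a wider cone, there is $\beta$ such that, for $z\in\Gamma_{\theta,\beta}$, the point $\zeta=z+\varphi_\mu(z)$ satisfies
$$\zeta\in\Gamma_{\theta/2,\beta/2},\qquad |z|/2\leq|\zeta|\leq2|z|,\qquad|d\zeta/dz|\leq2.$$
Let $q(z)=\varphi_\mu(z)/z$. Since $G_\mu(\zeta)=1/z$, formula (\ref{cone}) gives $q(z)=\int x(\zeta-x)^{-1}\mu(dx)$ and
$$|\Im q(z)|+|zq'(z)|\leq C\int\frac{|x||z|}{x^2+|z|^2}\,\mu(dx),$$
where $C$ depends only on $\theta$. On each of the two rays bounding the cone, with $r=|z|$ and $R\geq\beta$, we obtain
\begin{equation}\label{tail}
\int_R^\infty\big(|\Im q(z)|+|zq'(z)|\big)\frac{dr}{r}\leq C\int\arctan\frac{|x|}{R}\,\mu(dx).
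\end{equation}
This tends to $0$ as $R\to\infty$, uniformly over the family.

\subsection{Construction and classification of the invariants}

\subsubsection{}\label{direct}
Let $\gamma$ be the boundary of $\Gamma_{\theta,\beta}$ and $\bar\gamma$ its mirror image, both oriented from left to right. Whenever the limit exists, put
$$I_\mu[g]=\lim_{R\to\infty}\frac1{2\pi i}\Big(\int_{\bar\gamma\cap\{|z|\leq R\}}-\int_{\gamma\cap\{|z|\leq R\}}\Big)g(z)\varphi_\mu(z)\,dz .$$
For $\ell\in\cE$, bounded on $S_\theta$, we define
\begin{equation}\label{def}
\Lambda_\ell(\mu)=I_\mu\Big[\frac{\ell(z)}{z^2}\Big]=-\frac1\pi\int_\gamma\Im\Big(\ell(z)\varphi_\mu(z)\frac{dz}{z^2}\Big).
\end{equation}

Let us show that this improper integral converges, uniformly over tight families. On the ray $z=re^{i\theta}$ the integrand is
$$(\Re\ell\;\Im q+\Im\ell\;\Re q)\,\frac{dr}r.$$
The first term is controlled by (\ref{tail}). For the second one, Cauchy's theorem and the fact that $\ell$ is real on $\R$ give
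$$M(r):=\int_0^r\Im\ell(se^{i\theta})\frac{ds}s=\int_0^\theta\Re\ell(re^{it})\,dt,$$
so that $M$ is bounded. Integrating by parts,
$$\Big|\int_R^{R'}\Re q\;dM\Big|\leq\|M\|_\infty\Big(|q(Re^{i\theta})|+|q(R'e^{i\theta})|+\int_R^\infty|q'(re^{i\theta})|\,dr\Big),$$
which tends uniformly to $0$ as $R\to\infty$, by (\ref{tail}) and section \ref{transforms}. The other ray is treated in the same way.

Since $q\to0$ in cones, Cauchy's theorem shows that (\ref{def}) is unchanged when $\beta$ increases or $\theta$ decreases. Therefore $\Lambda_\ell$ is an additive invariant, depending linearly on $\ell$. It is weakly continuous, because a convergent sequence is tight and its Voiculescu transforms converge uniformly on bounded parts of $\gamma$.

If $\mu$ has compact support we can deform the contours, inside $S_\theta$, into a large circle, and we find
\begin{equation}\label{series}
\Lambda_\ell(\mu)=\sum_{n\geq1}c_n\kappa_n(\mu).
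\end{equation}
The free Poisson law with cumulants $\kappa_n=x^n$ gives the value $\ell(x)$, so that $\Lambda_\ell$ determines $\ell$.

If $\varphi_\mu$ is the function (\ref{rep}), then $\Lambda_\ell(\mu)$ is equal to (\ref{LK}). For $\sigma$ with compact support this follows from (\ref{series}) and the identity $\frac{1+xz}{z-x}=x+\frac{1+x^2}{z-x}$. The general case follows by truncating $\sigma$, the integrand in (\ref{LK}) being bounded.

\subsubsection{}\label{inversion}
We now recover $\mu$ from its invariants, by the usual inversion of a Borel transform. Let $g$ be a rational function, $O(|z|^{-2})$ at infinity, with no pole on the contours. Closing them by arcs of circles, whose contribution vanishes since $\varphi_\mu(z)=o(z)$, we get
\begin{equation}\label{res}
I_\mu[g]=-\sum\operatorname{Res}(g\varphi_\mu),
\end{equation}
where the sum runs over the poles in $\Gamma_{\theta,\beta}$ and in its mirror image. In particular $I_\mu[z^{-2}]=0$. For $s>0$ let
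$$A_\mu(s)=\Lambda_{e^{-sz^2}-1}(\mu)=I_\mu[z^{-2}e^{-sz^2}],\qquad B_\mu(s)=\Lambda_{ze^{-sz^2}}(\mu)=I_\mu[z^{-1}e^{-sz^2}].$$
If $y>\beta$ then $\Re(y^2+z^2)\geq c(1+|z|^2)$ on the contours, for some $c>0$. Fubini's theorem and (\ref{res}) give
\begin{equation}\label{inv}
\int_0^\infty e^{-sy^2}\big(B_\mu(s)+iyA_\mu(s)\big)ds=I_\mu\Big[\frac1{z^2(z-iy)}\Big]=\frac{\varphi_\mu(iy)}{y^2}.
\end{equation}

\subsubsection{}\label{automatic}
In the other direction, let $\Lambda$ be any additive invariant. By Theorem \ref{group} the formula $\Lambda(\varphi_\mu-\varphi_\nu)=\Lambda(\mu)-\Lambda(\nu)$ defines an additive map on $\cG$. We say that $\Lambda$ is \emph{tame} if this map is bounded on the unit ball of every $\cB_u$. It is then a continuous linear form on each of these spaces. Lemma \ref{conv}, applied to all subsequences of a convergent sequence, shows that a tame invariant is weakly continuous.

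Every Borel invariant is tame. Indeed, with the notation of Lemma \ref{absorb}, one has
\begin{equation}\label{ball}
\Lambda(\varphi)=\Lambda(\nu_\varphi)-2\Lambda(\rho)\qquad\text{for }\varphi\in\cB_u,\ |\Im\varphi|\leq u.
\end{equation}
Hence $\Lambda$ is Borel on the unit ball of $\cB_u$, and on the whole space since $\Lambda(\varphi)=n\Lambda(\varphi/n)$. By Baire's theorem one of the Borel sets $\{|\Lambda|\leq n\}$ is not meagre. By Pettis' theorem \cite[9.9]{K} the differences of its elements cover a neighbourhood of $0$, on which $|\Lambda|\leq2n$.

\subsubsection{}\label{converse}
Let $\Lambda$ be tame and put $c_n=\Lambda(z^{1-n})$ for $n\geq1$. For the constant function $u=R$ the domain $\Omega_u$ is the half-plane $\Im z>R$, and $\|z^{1-n}\|_u\leq(1+R)R^{-n}$. As $R$ is arbitrary, $\ell(z)=\sum c_nz^n$ is entire. A real series $\sum b_nz^{1-n}$ which converges near infinity converges in $\cB_R$ for large $R$, therefore
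\begin{equation}\label{coeff}
\Lambda\Big(\sum_{n\geq1}b_nz^{1-n}\Big)=\sum_{n\geq1}c_nb_n.
\end{equation}

Suppose that $\ell$ is unbounded on every $S_\theta$. For $k\geq2$ choose $p_k=x_k+iy_k$ with
$$|y_k|\leq2^{-k}|x_k|,\qquad|\ell(p_k)|\geq3^k,$$
and a number $\varepsilon_k$ of modulus $1$ such that $\varepsilon_k\ell(p_k)>0$. By (\ref{coeff}) the rational function
$$\psi_k(z)=\frac{\varepsilon_kp_kz}{z-p_k}+\frac{\bar\varepsilon_k\bar p_kz}{z-\bar p_k}$$
satisfies $\Lambda(\psi_k)=2|\ell(p_k)|\geq3^k$.

We estimate all the $\psi_k$ in a single space. The functions $u_k(z)=x_k^2\,\Im z/|z-x_k|^2$ belong to $\cH$ and $u_k(i)\leq1$, hence $u=\sum_{k\geq2}2^{-k}u_k\in\cH$. On $\Omega_u$ one has $|z-x_k|>2^{-k/2}|x_k|\geq2|y_k|$, so that $|z-p_k|$ and $|z-\bar p_k|$ are at least $\frac12|z-x_k|$. Thus $\psi_k$ is analytic there. Computing $2i\Im\psi_k(z)=\psi_k(z)-\psi_k(\bar z)$ we find
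$$|\Im\psi_k(z)|\leq\frac{2|p_k|^2\,\Im z}{|z-p_k||z-\bar p_k|}\leq16\,u_k(z)\leq16\cdot2^ku(z).$$
Moreover $|\psi_k(z_u)|\leq2\sqrt2\,|z_u|$ because $z_u$ is purely imaginary. It follows that $\|\psi_k\|_u=O(2^k)$, which contradicts tameness.

We conclude that $\ell\in\cE$. By (\ref{series}) and (\ref{coeff}), $\Lambda$ and $\Lambda_\ell$ agree on measures with compact support. Both are weakly continuous, so they are equal.

\subsection{The main theorem}
Sections \ref{direct} to \ref{converse} prove the following.

\begin{theorem}\label{main}
Let $\Lambda:\cM\to\R$ satisfy $\Lambda(\mu\boxplus\nu)=\Lambda(\mu)+\Lambda(\nu)$ for all $\mu,\nu$. The following conditions are equivalent.
\begin{enumerate}
\item $\Lambda$ is Borel measurable.
\item $\Lambda$ is weakly continuous.
\item $\Lambda$ is tame.
\item $\Lambda=\Lambda_\ell$ for a real entire function $\ell$, vanishing at $0$ and bounded on a double sector around the real axis.
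\end{enumerate}
The function $\ell$ is unique. The invariant $\Lambda_\ell$ is given by (\ref{def}) in general, by (\ref{series}) for measures with compact support and by (\ref{LK}) for freely infinitely divisible measures. These invariants separate the points of $\cM$, and $\mu$ is recovered from them by (\ref{inv}).
\end{theorem}

In particular a tight sequence $(\mu_n)$ converges to $\mu$ if and only if $A_{\mu_n}\to A_\mu$ and $B_{\mu_n}\to B_\mu$ pointwise.

\subsection{Some consequences}
In view of (\ref{LK}), the linear form $\ell\mapsto\Lambda_\ell(\mu)$ plays the role of a L\'evy measure for an arbitrary $\mu$. Infinite divisibility amounts to its positivity.

\begin{proposition}
A measure $\mu\in\cM$ is freely infinitely divisible if and only if $\Lambda_\ell(\mu)\geq0$ for every $\ell\in\cE$ which is nonnegative on $\R$.
\end{proposition}

\begin{proof}
Such a function has $\ell'(0)=0$, so that the condition is necessary by (\ref{LK}). Conversely, assume that it holds. Take finitely many points $p_j=iy_j$ with $y_j>\beta$, complex numbers $\xi_j$, and let
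$$f_s(z)=\sum_j\xi_j\,\frac{1-e^{-s(y_j^2+z^2)}}{z-p_j},\qquad\ell_s(z)=z^2f_s(z)\overline{f_s(\bar z)}.$$
Then $\ell_s\in\cE$ and $\ell_s\geq0$ on $\R$. As $s\to\infty$ the terms containing an exponential disappear from (\ref{def}), by dominated convergence, and (\ref{res}) gives
$$0\leq\lim_{s\to\infty}\Lambda_{\ell_s}(\mu)=-\sum_{j,k}\xi_j\bar\xi_k\,\frac{\varphi_\mu(p_j)-\overline{\varphi_\mu(p_k)}}{p_j-\bar p_k}.$$
By the Nevanlinna-Pick theorem, $\varphi_\mu$ agrees with a Nevanlinna function at the points $iy$, $y>\beta$. Hence $\varphi_\mu\in\cN$.
\end{proof}

Next we determine the free analogues of the characters $\mu\mapsto\int e^{ivx}\mu(dx)$.

\begin{corollary}
The weakly continuous maps $\chi:\cM\to\C$, not identically zero, such that $\chi(\mu\boxplus\nu)=\chi(\mu)\chi(\nu)$, are the maps $\exp(\Lambda_{\ell_1}+i\Lambda_{\ell_2})$ with $\ell_1,\ell_2\in\cE$.
\end{corollary}

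\begin{proof}
One has $\chi(\delta_0)=1$. The $n$-th convolution root of a freely infinitely divisible measure $\rho$ tends to $\delta_0$, hence $\chi(\rho)\neq0$. By Theorem \ref{group}(2), $\chi$ has no zero. Since $\cM$ is a convex subset of a locally convex space, $\chi$ has a continuous logarithm vanishing at $\delta_0$. This logarithm is additive because $\cM\times\cM$ is connected, and Theorem \ref{main} applies to its real and imaginary parts.
\end{proof}

Although there are many free substitutes for the mean, there is none for the variance. Recall that Boolean convolution $\uplus$ is defined by the additivity of $z-F_\mu(z)$.

\begin{corollary}\label{nohom}
Every nonnegative additive invariant is zero. Every homomorphism from $(\cM,\boxplus)$ to $(\cM,*)$ or to $(\cM,\uplus)$ takes its values in the point masses.
\end{corollary}

\begin{proof}
If $\Lambda\geq0$ on $\cM$, then (\ref{ball}) applied to $\pm\varphi$ gives $|\Lambda(\varphi)|\leq2\Lambda(\rho)$. Thus $\Lambda$ is tame, and $\Lambda=\Lambda_\ell$. Taking $\varphi_\rho=-iR$ and $\varphi=R^nz^{1-n}$ we get $|c_n|R^n\leq2R\,\Lambda(-i)$ for all $R>0$, so that $c_n=0$ for $n\geq2$. Also $c_1=0$, since $\Lambda(\delta_a)=c_1a$ is nonnegative for all real $a$.

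If $T$ is a homomorphism into $(\cM,\uplus)$, apply this to $\Im F_{T\mu}(i)-1$, which vanishes only when $T\mu$ is a point mass. If $T$ is a homomorphism into $(\cM,*)$, then by Theorem \ref{group}(2) each $T\mu$ is a factor of a classically infinitely divisible measure, so that its Fourier transform has no zero. For each real $v$ the map $\mu\mapsto-\log|\widehat{T\mu}(v)|$ is then a nonnegative additive invariant. Hence $|\widehat{T\mu}|\equiv1$ and $T\mu$ is a point mass.
\end{proof}

\section{The automorphisms of free convolution}

\subsection{The affine symmetries}
Dilation by $a\neq0$ is an automorphism of $(\cM,\boxplus)$, which changes $\varphi_\mu(z)$ into $a\varphi_\mu(z/a)$. Replacing $F_\mu(z)$ by $F_\mu(z-b)+b$, with $b$ real, changes $\varphi_\mu(z)$ into $\varphi_\mu(z-b)$ and gives another one. It is the subordination homomorphism of \cite{N} relative to $\delta_b$. Composing them we obtain continuous automorphisms $T_{a,b}$ with
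$$\varphi_{T_{a,b}\mu}(z)=a\,\varphi_\mu\Big(\frac{z-b}a\Big).$$

To study a general automorphism we let it act on the invariants. Let $\cK$ be the space of entire functions $f$ such that $z^2f\in\cE$, and write $L_f=\Lambda_{z^2f}$. By Theorem \ref{main} the $L_f$ are exactly the tame invariants which vanish on point masses. Since $\cE=z^2\cK\oplus\R\,ze^{-z^2}$, they determine a measure up to translation. By Theorem \ref{group}(3) they also determine an element of $\cG$ up to a real constant.

We shall use a known compactness property, cf.\ \cite{CG}, \cite{W}, whose short proof we include.

\begin{lemma}\label{factors}
If $\mu_n\boxplus\nu_n=\lambda$ for all $n$, then suitable translates of the $\mu_n$ have a weakly convergent subsequence. Consequently each $L_f$ is bounded on the set of factors of $\lambda$.
\end{lemma}

\begin{proof}
By section \ref{subord}, $G_\lambda=G_{\mu_n}\circ\omega_n$, and the measure of $z-\omega_n(z)$ in (\ref{rep}) is dominated by that of $z-F_\lambda(z)$. Translating $\mu_n$ adds a real constant to $\omega_n$, so we may assume $\Re\omega_n(i)=0$. Along a subsequence $\omega_n\to\omega$, with $z-\omega(z)$ in $\cN$, and $\mu_n$ converges vaguely to a measure $\mu$. Then $G_\lambda=G_\mu\circ\omega$, and the behaviour at $i\infty$ shows that $\mu$ has mass one.
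\end{proof}

\subsection{Determination of the automorphisms}
Let $T:\cM\to\cM$ be a bijection such that $T(\mu\boxplus\nu)=T\mu\boxplus T\nu$.

\subsubsection{}
The point masses are the invertible elements of $(\cM,\boxplus)$, as $\Im\varphi_\mu\leq0$ for every $\mu$. Hence $T$ permutes them. It also permutes the freely infinitely divisible measures.

Let $f\in\cK$. In the situation of Lemma \ref{absorb} one has $\nu_\varphi\boxplus\nu_{-\varphi}=\rho^{\boxplus4}$, so that all the $T\nu_\varphi$ are factors of one measure. By Lemma \ref{factors} and (\ref{ball}) the invariant $L_f\circ T$ is tame. It vanishes on point masses, therefore
$$L_f\circ T=L_{T^*f}$$
for a unique $T^*f\in\cK$. The map $T^*$ has inverse $(T^{-1})^*$.

\subsubsection{}
For $x\in\R$ and $t>0$ let $\pi_{x,t}$ be the measure with Voiculescu transform $t/(z-x)$. By (\ref{series}) one has $L_f(\pi_{x,t})=tf(x)$. The translates of the $\pi_{x,t}$ are the freely infinitely divisible measures whose measure $\sigma$ is nonzero and carried by a single point.

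This class has an algebraic description. A nonzero $\sigma$ is carried by a point if and only if the positive measures below it are totally ordered. Moreover the order between the measures $\sigma$ is the relation of divisibility within the semigroup of freely infinitely divisible measures. Hence $T\pi_{x,1}$ is a translate of some $\pi_{h(x),w(x)}$, with $w(x)>0$, and
\begin{equation}\label{weighted}
T^*f(x)=w(x)f(h(x))\qquad(x\in\R,\ f\in\cK).
\end{equation}

It follows that $h=T^*(ze^{-z^2})/T^*(e^{-z^2})$ extends to a meromorphic function on $\C$, with no real pole. The same holds for the function $\tilde h$ attached to $T^{-1}$. Applying $T^*(T^{-1})^*$ to $e^{-z^2}$ and to $ze^{-z^2}$ gives $\tilde h(h(x))=x$ on $\R$, hence everywhere outside the poles of $h$. Thus $h$ is injective outside its poles, so it is a M\"obius map. As it maps $\R$ into $\R$ it is affine, $h(x)=ax+b$.

The function attached to $T_{a,b}$ is also $ax+b$. Replacing $T$ by $T_{a,b}^{-1}\circ T$ we may therefore assume that $h(x)=x$. Then $w=e^{z^2}T^*(e^{-z^2})$ is entire and $T^*f=wf$.

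\subsubsection{}
It remains to show that $w=1$, and here we use measures which are not infinitely divisible. Conjugating $T$ by $T_{1,x}$ replaces $w$ by $w(\cdot+x)$, so it is enough to prove that $w(0)=1$.

Write $w(z)=\sum w_jz^j$ and let $\mu_\varepsilon=\frac12(\delta_{-\varepsilon}+\delta_\varepsilon)$. Its Voiculescu transform is $\frac12(\sqrt{z^2+4\varepsilon^2}-z)$, so that its odd cumulants vanish and
$$\kappa_2=\varepsilon^2,\qquad\kappa_4=-\varepsilon^4,\qquad|\kappa_n|\leq(2\varepsilon)^n.$$
For $n\geq2$ put $\kappa'_n=\sum_{j\geq0}w_j\kappa_{n+j}$. The series $\sum_{n\geq2}\kappa_n'z^{1-n}$ converges near infinity, and by (\ref{coeff}) every $L_f$ takes on it the value $L_{wf}(\mu_\varepsilon)=L_f(T\mu_\varepsilon)$. It therefore differs from $\varphi_{T\mu_\varepsilon}$ by a real constant. Thus $T\mu_\varepsilon$ has compact support, with cumulants
$$\kappa'_2=w_0\varepsilon^2+O(\varepsilon^4),\qquad\kappa'_4=-w_0\varepsilon^4+O(\varepsilon^6).$$
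Its centred moments satisfy $0\leq m_4-m_2^2=\kappa_4'+(\kappa_2')^2$. Letting $\varepsilon\to0$ we get $w_0^2\geq w_0$, that is $w_0\geq1$. The same argument applies to $T^{-1}$, whose weight is $1/w$, and gives $w_0\leq1$.

Hence $T^*$ is the identity, and $T\mu$ is a translate of $\mu$ by an amount which depends additively on $\mu$.

\subsection{The symmetry theorem}
Returning to the original $T$, we have obtained the first assertion of the following result.

\begin{theorem}\label{aut}
For every automorphism $T$ of the semigroup $(\cM,\boxplus)$ there are real numbers $a\neq0$ and $b$, and an additive invariant $\Lambda$, such that
$$\varphi_{T\mu}(z)=a\,\varphi_\mu\Big(\frac{z-b}a\Big)+\Lambda(\mu).$$
The Borel automorphisms are continuous. They are exactly the maps of this form with $\Lambda=\Lambda_\ell$, where $\ell\in\cE$ and $a+\ell'(0)\neq0$.
\end{theorem}

For the remaining assertions, note that $\Lambda$ is Borel when $T$ is, so that Theorem \ref{main} applies. A map of the stated form is bijective on translation classes and satisfies $T(\mu\boxplus\delta_c)=T\mu\boxplus\delta_{(a+\ell'(0))c}$. It is therefore bijective exactly when $a+\ell'(0)\neq0$.

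Up to recentring, the symmetry group of free convolution is thus the affine group of the line. Its nontrivial one-parameter subgroups are of two types. The dilations about a point give the usual notion of self-similarity. The translations give the flow which appears in Biane's formula (\ref{biane}).

\begin{thebibliography}{HMSU}

\bibitem[BP]{BP} H. Bercovici, V. Pata, \emph{Stable laws and domains of attraction in free probability theory}, with an appendix by P. Biane. Ann. of Math. 149 (1999), 1023--1060.

\bibitem[BV1]{BV1} H. Bercovici, D. Voiculescu, \emph{Free convolution of measures with unbounded support}. Indiana Univ. Math. J. 42 (1993), 733--773.

\bibitem[BV2]{BV2} H. Bercovici, D. Voiculescu, \emph{Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables}. Probab. Theory Related Fields 103 (1995), 215--222.

\bibitem[B1]{B1} P. Biane, \emph{Processes with free increments}. Math. Z. 227 (1998), 143--174.

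\bibitem[B2]{B2} P. Biane, \emph{Nonlinear free L\'evy-Khinchine formula and conformal mapping}. arXiv:1908.00755.

\bibitem[CG]{CG} G. Chistyakov, F. G\"otze, \emph{The arithmetic of distributions in free probability theory}. Cent. Eur. J. Math. 9 (2011), 997--1050.

\bibitem[HMSU]{HMSU} I. Hotta, W. M{\l}otkowski, N. Sakuma, Y. Ueda, \emph{On freely quasi-infinitely divisible distributions}. arXiv:2107.09473.

\bibitem[K]{K} A. Kechris, \emph{Classical descriptive set theory}. Springer, 1995.

\bibitem[L]{L} R. Lenczewski, \emph{Decompositions of the free additive convolution}. J. Funct. Anal. 246 (2007), 330--365.

\bibitem[M1]{M1} L. Mattner, \emph{What are cumulants?} Doc. Math. 4 (1999), 601--622.

\bibitem[M2]{M2} L. Mattner, \emph{Cumulants are universal homomorphisms into Hausdorff groups}. Probab. Theory Related Fields 130 (2004), 151--166.

\bibitem[N]{N} A. Nica, \emph{Multi-variable subordination distributions for free additive convolution}. J. Funct. Anal. 257 (2009), 428--463.

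\bibitem[V]{V} D. Voiculescu, \emph{Addition of certain non-commuting random variables}. J. Funct. Anal. 66 (1986), 323--346.

\bibitem[W]{W} J. D. Williams, \emph{A Khintchine decomposition for free probability}. Ann. Probab. 40 (2012), 2236--2263.

\end{thebibliography}

\end{document}
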